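\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\title{Matching in any fixed dimension admits\\
an $\tilde O(\sqrt{\log n})$-competitive algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
\noindent We give a randomized online matching algorithm with competitive ratio $O(\sqrt{\log n}\,(\log\log n)^{5/2})$ in the plane, and more generally in every metric of bounded doubling dimension, where the best known ratio was $O(\log n)$. Together with the lower bound of Peserico and Scquizzato, this shows that the optimal ratio in every finite-dimensional normed space is $(\log n)^{1/2+o(1)}$.
\end{abstract}

\section{Online matching, in low dimension}
An instance of \emph{online metric matching}~\cite{KP93,KMV94} consists of $n$ \emph{servers}, known from the start, and $n$ \emph{requests}, revealed in sequence, all located in a metric space. Each request has to be given its own server, immediately and irrevocably, and pays the distance to it. A randomized algorithm is \emph{$c(n)$-competitive} if on every instance fixed in advance its expected cost is at most $c(n)$ times the cost $\OPT$ of a cheapest perfect matching.

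The natural applications, such as sending vehicles to passengers or assigning goods described by a few measurements, take place in spaces of small dimension. A space has \emph{doubling dimension} at most $\kappa$ if every ball can be covered by $2^\kappa$ balls of half the radius. For instance, $\mathbb R^k$ has doubling dimension $O(k)$ under any norm.

On the algorithmic side, general metrics admit the ratio $O(\log^2 n)$~\cite{BBGN14}, which improved on $O(\log^3 n)$~\cite{MNP06}. For bounded doubling dimension Gupta and Lewi~\cite{GL12} obtained $O(\log n)$, a bound recently rederived in~\cite{GRV26}. These results embed the metric into a random tree, a step that by itself loses a factor of order $\log n$ in the plane. On the line $O(\log n)$ is also attainable deterministically~\cite{R18}. Smaller ratios are known when matches can be revised~\cite{GKS20,MN20} or requests are random~\cite{FMV26,FK26,GGPW19}.

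On the side of impossibility, uniform metrics force the ratio $\Omega(\log n)$~\cite{MNP06}, and deterministic algorithms in the plane have ratio $\Omega(\sqrt n)$~\cite{NR17}. Peserico and Scquizzato~\cite{PS23} showed that every randomized algorithm has ratio $\Omega(\sqrt{\log n})$ on the line, and hence in every normed space (see Remark~2 for a claimed improvement). This leaves the exponent of $\log n$ between $1/2$ and $1$, and leaves open whether it grows when one passes from the line to the plane and beyond. We show that it is $1/2$ in every fixed dimension.

\section{An $\tilde O(\sqrt{\log n})$-competitiveness bound}
Fix an integer $\kappa\ge1$ bounding the doubling dimension. All hidden constants depend only on $\kappa$. We use just one property of the space, which subsets inherit: a set of diameter at most $D$ whose points are at least $r\le D$ apart has at most $(4D/r)^\kappa$ points.

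An \emph{$r$-net} is a maximal subset with pairwise distances at least $r$. To draw a \emph{random $D$-partition}, order a $D/4$-net, choose a radius uniformly in $[D/4,D/2]$, and assign each point to the first net point within that radius (cf.~\cite{GKL03}). The parts have diameter at most $D$. Two points $x,y$ are separated with probability $O(d(x,y)/D)$, because the radius must fall between their distances to one of $O(1)$ net points.

Until the proof of the theorem we consider \emph{basic} instances. In these the servers $S$ and the requests $r_1,\dots,r_n$ lie in a known finite set $X$ whose nonzero distances are in $[1,2^L]$, where $n\le 2^L$ and the integer $L$ exceeds a sufficiently large constant. Several servers and requests may share a point.

We add and subtract multisets of points, and write $[x]$ for a single copy of the location of $x$. If $\nu$ is the difference of two multisets of equal size, $\|\nu\|$ is the cost of a cheapest matching between them; it is subadditive in $\nu$. It suffices to produce online multisets $F_0=S,F_1,\dots,F_n$ with $|F_t|=n-t$, and to bound
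\begin{equation}\label{eq:cost}
\sum_t\bigl\|F_t+[r_t]-F_{t-1}\bigr\|.
\end{equation}
Indeed, we can imagine moving the unmatched servers from $F_{t-1}$ to $F_t+[r_t]$, and give $r_t$ the one that reaches it. By the triangle inequality the real cost is no greater than the distance moved.

\medskip
\noindent\textbf{Random costs.}
Let $\epsilon_0>0$ be a small constant, fixed in Lemma~\ref{lem:noise}, and for integers $j$ set
\begin{gather*}
Q=L^4,\qquad a=3\kappa+2,\qquad A=\ln^2L,\qquad \epsilon=\epsilon_0/\sqrt{L\ln L},\\
\theta_j=Q^j/4,\qquad \rho_j=\theta_{j-1},\qquad \tau_j=\theta_{j-a}.
\end{gather*}
Let $J\le L$ be the least integer with $\theta_J\ge 2^{L+2}$. For $1\le j\le J$ let $\mathcal P_j$ be a random $\theta_{j+1}$-partition of $X$ into \emph{cells}, with a single cell if $\theta_{j+1}\ge2^L$. Put
\[
d'(x,y)=d(x,y)+\sum_{j:\ \mathcal P_j\text{ separates }x,y}2\theta_j .
\]
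Then $E[d'(x,y)]\le(1+O(J/Q))\,d(x,y)\le 2d(x,y)$. For the analysis, fix an optimal offline matching $r\mapsto s_r$. Let $V=2\sum_r d'(r,s_r)$, and let $V_C$ be the same sum restricted to the requests in a cell $C$. Thus $E[V]\le4\,\OPT$.

Next, for each \emph{scale} $\lambda\in\{2^{-3},2^{-2},\dots,2^L\}$ and each point $y$ of a $\lambda$-net of $X$, define the \emph{bump}
\[
g(x)=\min\{\lambda,\max\{0,\,3\lambda-d(x,y)\}\}.
\]
Bumps are $1$-Lipschitz, and only $O(L)$ of them are nonzero at any point. Give each bump two \emph{coefficients} $\xi_g,\xi'_g$, all independent, with density proportional to $e^{-|u|}$ on $[-A,A]$. Let
\[
\psi=\epsilon\sum_g\xi_g\,g,\qquad
\phi(x)=\min_{y\in X}\Bigl\{\psi(y)+\frac{d(x,y)}4\Bigr\}+\frac1{L^2}\sum_g\xi'_g\,g(x).
\]
The function $\psi$ is always $L$-Lipschitz, and both terms of $\phi$ are always $\frac14$-Lipschitz. The \emph{cost} of a request--server pair is
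\[
c(r,s)=d'(r,s)+\phi(r)-\phi(s).
\]
It satisfies $d(r,s)/2\le c(r,s)\le 2d'(r,s)$ and $c(r,s)<\theta_J$. It is at least $2\theta_j$ if $\mathcal P_j$ separates $r$ from $s$.

\medskip
Our guide is the Permutation algorithm of~\cite{KP93,KMV94}, run on the costs $c$ in the manner of ``follow the perturbed leader''~\cite{KV05}. The term $\phi$ does not change the cost of any perfect matching. Its amplitude $\epsilon$ can be almost $1/\sqrt L$ because random contributions of different scales cancel, as in the Euclidean embeddings of~\cite{GKL03}.

Lemma~\ref{lem:mono} lets us split each match of the guide into jumps, one for each level $j$. Lemmas~\ref{lem:noise} and~\ref{lem:long} show that the jumps that are not very short for their level have total length $\tilde O(\sqrt L)\,\OPT$. The very short jumps may be too many to imitate. We therefore ignore jumps made where free servers are plentiful, and compensate using the two routines of Lemmas~\ref{lem:chase} and~\ref{lem:assign}. Lemma~\ref{lem:alg} shows that few jumps remain and that the compensation is cheap.

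\medskip
\noindent\textbf{The guide.}
Given nonnegative \emph{penalties} $\pi$ on the requests, let $M(\pi)$ be the partial matching that minimizes the cost of its pairs plus the penalties of its unmatched, or \emph{rejected}, requests. Let $\val(\pi)$ be this minimum. We break ties by adding $\eta2^{-i}$ to the cost of the $i$th request--server pair, for an infinitesimal $\eta>0$. Then $M(\pi)$ is unique, and rejects every request of penalty $0$.

\begin{lemma}\label{lem:mono}
Let $\pi\le\pi'$. Every server used by $M(\pi)$ is used by $M(\pi')$. Every request rejected by $M(\pi)$ whose penalty is unchanged is rejected by $M(\pi')$. If only the penalty of $r$ changes, the two matchings either coincide or differ by one alternating path. This path leads from $r$, which becomes matched, to a newly used server or a newly rejected request.
\end{lemma}
\begin{proof}
Consider a component of the symmetric difference. Let $I$ be the set of its requests matched only by $M(\pi)$, and $I'$ the set of those matched only by $M(\pi')$. Switching the component makes each matching strictly worse for its own penalties. The two losses add up to
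\[
\sum_{r\in I'}(\pi'_r-\pi_r)-\sum_{r\in I}(\pi'_r-\pi_r)>0 .
\]
So the component is a path that starts, with an edge of $M(\pi')$, at a request whose penalty has grown. By parity it ends at a server used only by $M(\pi')$ or at a request matched only by $M(\pi)$. All three claims follow.
\end{proof}

When only the penalty of $r$ is raised, call the increase of $\val$ the \emph{gain}, and the other end of the path the \emph{endpoint}. If there is no path, the endpoint is $r$.

Say that a function of the coefficients is \emph{driven by} $(x,z)$ if, as a function of any single coefficient, it is continuous and piecewise linear, with derivative $\dot\phi(x)-\dot\phi(z)$ at all but finitely many values. Here $\dot\phi$ is the derivative of $\phi$ with respect to that coefficient, and the points $x,z$ at which it is evaluated may depend on the coefficients.

For fixed penalties, \emph{the gain of a raise at $r$ with endpoint $z$ is driven by $(r,z)$.} To see this, let $Z$ be the multiset of used servers and rejected requests of a partial matching. Its objective value is $\sum_t\phi(r_t)-\sum_{y\in Z}\phi(y)$ plus terms independent of the coefficients. A minimum of finitely many continuous piecewise linear functions has the derivative of any minimizer, except at finitely many values. Finally, the raise changes the optimal $Z$ by $[z]-[r]$.

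For any integer \emph{level} $j\le J$, give penalty $\theta_j$ to $r_1,\dots,r_t$ and $0$ to the other requests. Let $U^j_t$ be the set of servers then used. Let $\gamma^j_t$ and $z^j_t$ be the gain and the endpoint of the raise that leads from $t-1$ to $t$. All these can be computed online. By Lemma~\ref{lem:mono}, $U^j_t$ grows with both $t$ and $j$. Moreover $\gamma^j_t$ is nonnegative and nondecreasing in $j$, since it is the measure of the set of $u\in[0,\theta_j]$ such that $r_t$ is rejected when its own penalty is $u$.

At level $J$ none of $r_1,\dots,r_t$ is rejected, so $z^J_t$ is a server. At levels $j\le0$ only pairs at distance $0$ are matched, so $z^j_t$ is located at $r_t$. If $j\ge1$ and no penalty exceeds $\theta_j$, the optimization splits into independent problems on the cells of $\mathcal P_j$. The endpoint of a raise at $r$ then lies in the cell of $r$. Consequently
\begin{equation}\label{eq:local}
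d(r_t,z^j_t)\le\theta_{j+1}\quad(j\le J),\qquad\qquad
\sum_{t:\,r_t\in C}\gamma^j_t\le V_C\quad(C\in\mathcal P_j).
\end{equation}
For the second bound, note that the sum is the optimum within $C$ at time $n$. One feasible solution matches $r$ to $s_r$ if $s_r\in C$, and otherwise rejects $r$ at a price $\theta_j\le d'(r,s_r)$.

The next lemma says that a distant endpoint forces a large expected gain. Write $\langle u\rangle_j=u$ if $u\ge20\tau_j$, and $\langle u\rangle_j=0$ otherwise.

\begin{lemma}\label{lem:noise}
Fix the partitions, a cell $C\in\mathcal P_j$ and finitely many points $p_i\in C$. Let $\Gamma_i\ge0$ be driven by $(x_i,z_i)$. Suppose that for all values of the coefficients $x_i,z_i\in C$, $d(p_i,x_i)\le\tau_j$ and $\sum_i\Gamma_i\le V_C$. Then
\[
E\Bigl[\sum_i\langle d(p_i,z_i)\rangle_j\Bigr]\le O\Bigl(\frac{\log L}\epsilon\Bigr)\,E\Bigl[\sum_i\Gamma_i\Bigr]+\frac{V_C}L .
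\]
\end{lemma}
\begin{proof}
Call $\xi$ \emph{calm} if $\psi(x)-\psi(y)\le d(x,y)/8$ for all $x\in C$ and $y\in X$ with $d(x,y)>\tau_j$. We first show that $\xi$ is calm with probability at least $1-L^{-4}$.

For fixed $x'\ne y'$, the quantity $(\psi(x')-\psi(y'))/(\epsilon\, d(x',y'))$ is a sum of at most $b=\Theta(L)$ coefficients with weights in $[-1,1]$. For $|u|\le\frac12$ we have $E[e^{u\xi_g}]\le(1-u^2)^{-1}\le e^{2u^2}$. Taking $u=1/(64\epsilon b)$ gives
\[
\Pr\bigl[\psi(x')-\psi(y')>d(x',y')/16\bigr]\le e^{2bu^2-u/(16\epsilon)}=L^{-\Omega(1/\epsilon_0^2)} .
\]
For each power of two $D\in[1,2^L]$ with $D>\tau_j/2$, apply this to all pairs of points of a $D/(100L)$-net of $X$ that lie within $3D$ of $C$. Since $C$ has diameter at most $2Q^{a+1}D$, there are $L^{O(1)}$ pairs in total. For small $\epsilon_0$, with probability at least $1-L^{-4}$ none of them is exceptional. In that case, given $x\in C$ and $y$ with $d(x,y)>\tau_j$, choose $D$ with $D\le d(x,y)<2D$ and pass to the nearest net points $x',y'$. As $\psi$ is $L$-Lipschitz,
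\[
\psi(x)-\psi(y)\le d(x',y')/16+D/50\le d(x,y)/8 .
\]

Now consider the $O(\log L)$ scales $\lambda\in[2\tau_j,\theta_{j+1}]$, and let $I_{i,\lambda}$ be the indicator of $d(p_i,z_i)\ge5\lambda$. Then
\begin{equation}\label{eq:scales}
\langle d(p_i,z_i)\rangle_j\le10\sum_\lambda\lambda I_{i,\lambda}.
\end{equation}
Fix $i$ and $\lambda$, and a bump $g$ of scale $\lambda$ centered within $\lambda$ of $p_i$. At all points within $\tau_j$ of $x_i$, the bump takes its maximum value $\lambda$. If $I_{i,\lambda}=1$, it vanishes at all points within $\tau_j$ of $z_i$. Hence, almost everywhere,
\begin{equation}\label{eq:weak}
\partial\Gamma_i/\partial\xi'_g\ge L^{-2}\lambda I_{i,\lambda}.
\end{equation}
Next vary $\xi_g$ alone, along a segment that contains a calm $\xi$. Since $2A\epsilon<1/8$, on the whole segment $\psi(x)-\psi(y)<d(x,y)/4$ whenever $x\in C$ and $d(x,y)>\tau_j$. So for $x\in C$ every minimizer $y$ in the definition of $\phi(x)$ is within $\tau_j$ of $x$. Almost everywhere on the segment $\dot\phi(x)=\epsilon g(y)$, and therefore
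\begin{equation}\label{eq:strong}
\partial\Gamma_i/\partial\xi_g\ge\epsilon\lambda I_{i,\lambda}.
\end{equation}

The density $f$ of a coefficient satisfies $|f'|=f$ almost everywhere, and $f(A)\le e^{-A}$. For a nonnegative, continuous, piecewise linear $\Gamma$, integration by parts gives
\[
\int_{-A}^A\Gamma'f\le\int_{-A}^A\Gamma f+e^{-A}\,\Gamma(A).
\]
Apply this to~\eqref{eq:strong} on every segment that contains a calm point, and to~\eqref{eq:weak} with $\xi$ fixed. We obtain
\begin{align*}
\epsilon\lambda\,E[I_{i,\lambda}\mathbf 1_{\xi\text{ calm}}]&\le E[\Gamma_i]+e^{-A}E[\Gamma_i\mid\xi_g=A],\\
L^{-2}\lambda\,E[I_{i,\lambda}\mid\xi]&\le E[\Gamma_i\mid\xi]+e^{-A}E[\Gamma_i\mid\xi,\ \xi'_g=A].
\end{align*}
Sum over $i$, grouping the indices that share the same $g$. There are $L^{O(1)}$ groups, so in each line the last terms add up to at most $L^{O(1)}e^{-A}V_C\le V_C/L^3$. Using the second line for the $\xi$ that are not calm,
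\[
\lambda\sum_iE[I_{i,\lambda}]\le\frac1\epsilon E\Bigl[\sum_i\Gamma_i\Bigr]+\frac{V_C}{\epsilon L^3}+L^{-4}\cdot2L^2V_C
\le\frac1\epsilon E\Bigl[\sum_i\Gamma_i\Bigr]+\frac{3V_C}{L^2}.
\]
Sum over $\lambda$ and use~\eqref{eq:scales}.
\end{proof}

For $1\le j\le J$, the \emph{jump} of level $j$ at time $t$ goes from $z^{j-1}_t$ to $z^j_t$. It stays in the cell $C\in\mathcal P_j$ that contains $r_t$. (Cells of different levels are regarded as distinct.) Let
\[
Y_C=\sum_{t:\,r_t\in C}\bigl([z^j_t]-[z^{j-1}_t]\bigr),\qquad\qquad
\Lambda=\sum_{j=1}^J\sum_t\langle d(r_t,z^j_t)\rangle_j .
\]
Let $k_C$ be the number of jumps in $C$ for which $z^{j-1}_t$ is a request. Then $k_j=\sum_{C\in\mathcal P_j}k_C$ is the number of requests rejected at level $j-1$ at time $n$.

\begin{lemma}\label{lem:long}
Fix the partitions. Then $\sum_jk_j\rho_j\le2V$ always, and both $\Lambda$ and $\sum_j\sum_{C\in\mathcal P_j}\|Y_C\|$ have expectation $O(V\log L/\epsilon)$.
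\end{lemma}
\begin{proof}
Let $v_j=\sum_t\gamma^j_t$ be the optimum at level $j$ and time $n$. It is nondecreasing in $j$, and lies in $[0,V]$ by~\eqref{eq:local}. Evaluating the optimal matching of level $j-1$ at the penalties of level $j-2$ gives $v_{j-2}\le v_{j-1}-k_j(\theta_{j-1}-\theta_{j-2})$. So $k_j\rho_j\le2(v_{j-1}-v_{j-2})$, and the first claim follows.

For $\Lambda$, apply Lemma~\ref{lem:noise} in each $C\in\mathcal P_j$ to the points $r_t\in C$ and the functions $\gamma^j_t-\gamma^{j-a-1}_t\ge0$. These are driven by $(z^{j-a-1}_t,z^j_t)$, both points lie in $C$, and the other hypotheses hold by~\eqref{eq:local}. Over all cells and levels the functions add up to $\sum_j(v_j-v_{j-a-1})\le(a+1)V$. The terms $V_C/L$ add up to $JV/L\le V$.

For $Y_C$, fix $j$ and start from level $j-1$ at time $n$. Raise the penalties to $\theta_j$ one at a time, in an independent, uniformly random order $q_1,\dots,q_n$ of the requests. Let $z_i$ be the endpoint of the $i$th raise. Then
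\[
Y_C=\sum_{i:\,q_i\in C}\bigl([z_i]-[q_i]\bigr),
\]
since both sides are the change within $C$, from level $j-1$ to level $j$, of the multiset of used servers and rejected requests. For a fixed order, Lemma~\ref{lem:noise} applies to the gains with $p_i=x_i=q_i$, and the gains add up to $v_j-v_{j-1}$. So the terms of length at least $20\tau_j$ contribute $O(V\log L/\epsilon)$ in expectation over all levels.

It remains to count the shorter terms. The $i$th term is nonzero only if $q_i$ is rejected just before its raise. By Lemma~\ref{lem:mono} at most $k_j$ requests are rejected at any stage. Given the coefficients and $q_1,\dots,q_{i-1}$, the term is thus nonzero with probability at most $k_j/(n-i+1)$. Given the coefficients, the shorter terms therefore contribute in expectation at most $20\tau_jk_j(1+\ln n)\le k_j\rho_j$, and at most $2V$ over all levels.
\end{proof}

\noindent\textbf{Two routines.}
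The first is the random subtree rule of Gupta and Lewi~\cite{GL12}, for a single point. The second combines it with the priorities of Bansal et al.~\cite{BBGN14}; see also~\cite{GRV26}. In both, the input is revealed online and is independent of the routine's own random choices.

\begin{lemma}\label{lem:chase}
Given shrinking nonempty sets of objects located in a subset of $X$ of diameter at most $D$, one can \emph{chase} them, i.e.\ always stand on an object of the current set, moving an expected distance $O(D)$. An object is left only when it is removed.
\end{lemma}
\begin{proof}
Choose a constant $K\ge2$ such that $b=(8K)^\kappa$ satisfies $1+\ln b\le K/2$. Using a $D/(2K)$-net, split the subset into at most $b$ parts of diameter at most $D/K$. Order the parts at random, and chase recursively within the first part that is still nonempty.

List the parts by how long they stay nonempty, longest first. The $i$th is visited only if the random order puts it before the preceding $i-1$, which has probability $1/i$. So at most $K/2$ parts are visited in expectation. By induction, starting from single points, the expected distance is at most $\frac K2(D+K\cdot\frac DK)=KD$.
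\end{proof}

\begin{lemma}\label{lem:assign}
Consider \emph{sites} in $X$ with pairwise distances in $[\rho,Q^2\rho]$. Each has a capacity in $\{0,1,\dots,\infty\}$ that never increases. \emph{Proxies} appear at the sites over time. Suppose the final capacities add up to the number of proxies, and let $B$ be the least cost of transporting the proxies from their origins so as to fill the final capacities. Then the proxies can be kept on the sites, always within capacity, moving an expected total distance $O(B\log L)$. No proxy leaves a site while its capacity is infinite.
\end{lemma}
\begin{proof}
Let $H=\lceil\log_2Q^2\rceil$, and let $\mathcal Q_H$ be the partition of the sites into one part. For $0<h<H$ obtain $\mathcal Q_h$ by refining $\mathcal Q_{h+1}$ with a random $2^h\rho$-partition. Let $\mathcal Q_0$ consist of singletons. Then $\mathcal Q_h$ separates $x$ from $y$ with probability $O(d(x,y)/(2^h\rho))$.

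Each proxy has a \emph{rank}, initially $0$. Proxies are ordered by increasing rank, and within a rank by when they attained it. At each time step they are updated in this order. A site is \emph{available} to a proxy if its capacity exceeds the number of preceding proxies on it. A proxy of rank $h$ chases, with fresh random choices, the available sites in the part of $\mathcal Q_h$ that contains its origin. If there is none, its rank increases and it is updated again at its new place in the order. At rank $H$ some site is always available.

While a proxy keeps its rank, an unavailable site remains unavailable. Indeed, a preceding proxy leaves the site only if the site is filled by proxies that come earlier still. Also, the available sites do not depend on the proxy's own choices at that rank. So by Lemma~\ref{lem:chase} a stay at rank $h\ge1$ costs $O(2^h\rho)$ in expectation, including the first move. Rank $0$ costs nothing.

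Consider the proxies that originate in a part $P$ of $\mathcal Q_h$. When the last of them to exceed rank $h$ does so, $P$ is filled by proxies of rank at most $h$. These originate in $P$ and never exceed rank $h$. So the number that do exceed it is at most the number originating in $P$ minus the final capacity of $P$. At least that many proxies leave $P$ in the optimal transport. Hence $O(B/(2^h\rho))$ proxies reach rank $h+1$ in expectation, and each of the $H$ positive ranks costs $O(B)$.
\end{proof}

\noindent\textbf{The algorithm.}
For $1\le j\le J$, think of each server in $U^j_t\setminus U^{j-1}_t$ as carrying a \emph{particle} of level $j$. Since $U^{j-1}_t\subseteq U^j_t$ for all $t$, a jump acts on the particles as follows. If $z^{j-1}_t$ and $z^j_t$ are distinct servers, a particle \emph{moves} from the first to the second. If only $z^j_t$ is a server, a particle is \emph{born} there. If only $z^{j-1}_t$ is a server, the particle there \emph{dies}. Otherwise nothing changes. At most $k_C$ particles are born in a cell $C\in\mathcal P_j$, and they never leave it.

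In each cell $C\in\mathcal P_j$ choose a $\rho_j$-net of \emph{sites}, and put each point of $C$ in the \emph{district} of a nearest site. A cell has at most $N=Q^{3\kappa}$ sites. Give every server an independent, uniformly random \emph{color} in $\{1,\dots,J\}$.

Sites are initially \emph{open}, and once \emph{closed} they stay closed. Particles are \emph{awake} or \emph{asleep}, and are born awake. Each level may permanently \emph{mark} servers. A server is \emph{$j$-spare} at time $t$ if it has color $j$, lies outside $U^j_t$, and has not been marked by any level above $j$. The set of $j$-spare servers only shrinks.

When $r_t$ arrives we process the levels $j=J,\dots,1$ in this order. In each $C\in\mathcal P_j$ we do the following, where $m$ is the number of proxies created so far in $C$.
\begin{enumerate}
\item Close every open site whose district contains at most $m$ $j$-spare servers.
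\item Wake every sleeping particle that dies at time $t$, or whose position at time $t$ is farther than $3\rho_j$ from all open sites of $C$. It wakes at its old position, before any move or death. It leaves a permanent \emph{credit} at a site of $C$ that is within $3\rho_j$ of the old position and was open at the end of time $t-1$.
\item If the position at time $t$ of an awake particle is in the district of an open site, put the particle to sleep and create a proxy at that site. Mark the servers of all particles that remain awake.
\item Assign the proxies of $C$ to sites by Lemma~\ref{lem:assign}. An open site has infinite capacity, and a closed site has capacity equal to its number of credits. A proxy assigned to a closed site stands at the site. A proxy assigned to an open site chases, by Lemma~\ref{lem:chase}, the $j$-spare servers of the district not held by proxies that reached this site before it.
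\end{enumerate}
Finally, collecting the positions over all levels, we output
\[
F_t=S-U^J_t+(\text{sleeping particles})+(\text{credits})-(\text{proxies}).
\]

\begin{lemma}\label{lem:alg}
The algorithm is well defined, each $F_t$ is a multiset of $n-t$ points, and the resulting matching has expected cost $O(\sqrt L\log^{5/2}L)\cdot\OPT+1$.
\end{lemma}
\begin{proof}
\emph{Feasibility.} After each time step, every sleeping particle is within $3\rho_j$ of an open site, and every awake particle is in the district of a closed site. So the site required in step~2 exists. Also, only a particle that has just moved or been born can fall asleep, so $m$ grows by at most one at a time. By step~1, the district of every open site then has at least as many $j$-spare servers as the cell has proxies.

A site receives no credit after the time at which it closes, so capacities never increase. At time $n$ all sites are closed and all particles are awake. This follows by downward induction on $j$: since $U^J_n=S$, every server outside $U^j_n$ carries an awake particle of a higher level, so none is $j$-spare. In the end each cell therefore has as many credits as proxies. Steps 1--3 do not depend on the random choices of step~4, so Lemma~\ref{lem:assign} applies. At an open site a proxy gives up a server only when that server ceases to be spare. So each proxy there faces shrinking nonempty sets that are independent of its own choices, and Lemma~\ref{lem:chase} applies.

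The multiset $S-U^J_t+(\text{sleeping particles})$ consists of the servers outside $U^0_t$ that carry no awake particle. It includes all spare servers. Proxies of open sites hold distinct spare servers, because different levels use different colors. Proxies of closed sites are covered by credits. Hence $F_t\ge0$. The number of proxies equals that of sleeping particles plus credits, so $|F_t|=n-t$.

\smallskip
\emph{Splitting the cost.} Since $z^0_t$ is located at $r_t$, the multiset difference $F_t+[r_t]-F_{t-1}$ equals $\sum_j([z^{j-1}_t]-[z^j_t])$ plus the change in the last three terms of $F_t$. Call a jump \emph{hidden} if it goes from a server to itself, or if it moves a sleeping particle that does not wake. In the first case its term is zero, and in the second it is cancelled by the change in the sleeping particles. Call all other jumps \emph{exposed}.

For $C\in\mathcal P_j$ let $\Phi_C$ be the total length of its exposed jumps, and $m_C$ its final number of proxies. Let $m_j=\sum_{C\in\mathcal P_j}m_C$, and put
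\[
\Phi=\sum_j\sum_{C\in\mathcal P_j}\Phi_C,\qquad\qquad T=\sum_j(k_j+m_j)\rho_j .
\]
Falling asleep adds a sleeping particle and a proxy within $\rho_j$ of each other. Waking replaces a sleeping particle by a credit within $3\rho_j$. So~\eqref{eq:cost} is at most $\Phi+4T$ plus the distance moved by the proxies.

No particle is asleep at the end. Thus in each cell the waking positions minus the positions of falling asleep equal the net displacement of the hidden jumps, which is $Y_C$ minus that of the exposed ones. The transport cost $B$ of Lemma~\ref{lem:assign} is therefore at most $\|Y_C\|+\Phi_C+4m_C\rho_j$.

Each stay of a proxy at a site adds an expected $O(\rho_j)$ for leaving the site, chasing within its district and returning. A stay begins either with the creation of the proxy or with a move of length at least $\rho_j$ between sites. So, given the partitions $\mathcal P_j$, the coefficients and the colors, the expectation of~\eqref{eq:cost} is
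\begin{equation}\label{eq:total}
O(\log L)\cdot\Bigl(\Phi+T+\sum_j\sum_{C\in\mathcal P_j}\|Y_C\|\Bigr).
\end{equation}

\smallskip
\emph{Counting exposed jumps.} List the servers of each district of level $j$ in the order in which they enter $U^j_t$, with those that never enter at the end. The lists do not depend on the colors. Except with probability $nJ(1-1/J)^{L^3}\le nLe^{-L^2}$, for all $j$ any $L^3$ consecutive servers of a list of level $j$ include one of color $j$. Every matching costs at most $n2^L$, so the exception adds at most $1$ to the expected cost. We now exclude it.

Let $\mu_j$ be the number of servers marked by level $j$. Consider a district of a cell $C\in\mathcal P_j$ with $k_C\ge1$; other cells contain no particles. Let $t$ be the time at which its site closes, and $\mu'$ the number of its servers ever marked by higher levels. Level $j$ marks servers of the district only from time $t$ on, so these all lie outside $U^{j-1}_t$. At most $k_C$ of them lie in $U^j_t$. The servers of the district outside $U^j_t$ form a suffix of its list. By step~1 this suffix has at most $m_C+\mu'$ servers of color $j$, so its length is at most $L^3(m_C+\mu'+1)$. Summing over districts,
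\[
\mu_j\le2NL^3(k_j+m_j)+L^3\sum_{i>j}\mu_i .
\]
Multiply by $\rho_j$ and sum over $j$. Since $L^3\sum_{j<i}\rho_j\le\rho_i/2$, we get $\sum_j\mu_j\rho_j\le4NL^3T$.

An exposed jump of level $j$ starts at a request, or at a particle that wakes, or at a particle that was already awake. In the last case it starts at a server marked by level $j$, and each server is $z^{j-1}_t$ for at most one $t$. So level $j$ has at most $k_j+m_j+\mu_j$ exposed jumps. The length of a jump is at most
\[
\langle d(r_t,z^{j-1}_t)\rangle_{j-1}+\langle d(r_t,z^j_t)\rangle_j+40\tau_j ,
\]
and $\tau_j=\rho_j/(NQ)$. Therefore
\begin{equation}\label{eq:phi}
\Phi\le2\Lambda+\frac{40}{NQ}\cdot5NL^3T\le2\Lambda+T .
\end{equation}

\smallskip
\emph{Counting proxies.} A particle that wakes and survives is then farther than $3\rho_j$ from all open sites of its cell. It can fall asleep again only within $\rho_j$ of one of them. In between it travels at least $2\rho_j$ by exposed jumps. So $m_C\le k_C+\Phi_C/(2\rho_j)$, and Lemma~\ref{lem:long} gives $T\le4V+\Phi/2$. Together with~\eqref{eq:phi}, this yields $\Phi+T=O(\Lambda+V)$.

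Substitute into~\eqref{eq:total}, and use Lemma~\ref{lem:long} and $E[V]\le4\,\OPT$. The expected cost is $O(\log^2L/\epsilon)\cdot\OPT+1$, as claimed.
\end{proof}

A standard doubling argument now removes the restriction to basic instances.

\begin{theorem}
For every $\kappa$ there is a randomized online matching algorithm that is $O(\sqrt{\log n}\,(\log\log n)^{5/2})$-competitive in every metric space of doubling dimension at most $\kappa$.
\end{theorem}
\begin{proof}
Move each request to the location of its nearest server, matched or not. The total distance moved is at most $\OPT$, so this changes the ratio by a constant factor. Let $O_t$ be the least cost of matching the first $t$ moved requests. It is nondecreasing and known online. As long as $O_t=0$ we match at no cost.

For a power of two $W$ define an algorithm $\mathcal A_W$ as follows. Round every server location, with the servers and requests on it, to the nearest point of a $W/n$-net of the server locations. Link net points at distance at most $3W$. Each connected component has diameter at most $3nW$. In units of $W/n$ its nonzero distances thus lie in $[1,2^L]$, for a common admissible $L=O(\log n)$. Run the algorithm of Lemma~\ref{lem:alg} separately on each component.

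Suppose $O_t\le W$. After rounding, the first $t$ requests have a matching of cost at most $3W$, which must stay within components. Append one request at each server that this matching leaves unused. This yields at most $n$ basic instances of total optimum at most $3W$, and does not affect what $\mathcal A_W$ does up to time $t$. Undoing the rounding costs at most $2W$, and the additive terms of Lemma~\ref{lem:alg} total at most $W$. So on the first $t$ requests $\mathcal A_W$ has expected cost $O(W\sqrt L\log^{5/2}L)$.

At time $t$ let $W$ be the least power of two with $W\ge O_t$. Let $F_t$ be the set of servers that $\mathcal A_W$ leaves unmatched when run on $r_1,\dots,r_t$. While $W$ is unchanged, a term of~\eqref{eq:cost} is the cost of the current match of $\mathcal A_W$. When $W$ changes, the term is at most the cost so far of the old run plus that of the new run. So~\eqref{eq:cost} is at most twice the total cost of all runs. The values taken by $W$ are determined by the instance, and add up to at most $4O_n=O(\OPT)$.
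\end{proof}

\textbf{Remark 1:} By the theorem and the lower bound of~\cite{PS23}, the optimal randomized ratio in $\mathbb R^k$ is $(\log n)^{1/2+o(1)}$ for every fixed $k\ge1$ and every norm. We have not removed the factor $(\log\log n)^{5/2}$ between the two bounds. One $\log\log n$ comes from the scales in Lemma~\ref{lem:noise}, one from the ranks in Lemma~\ref{lem:assign}, and the remaining square root from the choice of $\epsilon$.

\textbf{Remark 2:} The preprint~\cite{W21} claims an $\Omega(\log n)$ lower bound on the line, which is incompatible with the theorem. Its Lemma~1 treats the random placement of a round's requests as independent of the servers left free by earlier rounds. However, the update phase of its construction makes the earlier requests depend on that placement.

\textbf{Remark 3:} Only the set of servers needs to have bounded doubling dimension, since requests are first moved onto it. The proof also covers sequences of fewer than $n$ requests, whose length need not be known in advance.

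\end{document}
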